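# A log-Sobolev trickle-down theorem for partite complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal I$ be the matrix of worst second eigenvalues of the codimension-2 links of a connected $n$-partite complex. The strongest known trickle-down theorems deduce spectral gaps from the hypothesis $\lambda_{\max}(\mathcal I)\le 1-\varepsilon$. From the same hypothesis we deduce a noise-stability inequality, which contains the optimal gap $\varepsilon/n$ and gives the sharp gap $r\varepsilon/n$ at every level $r$. If nonzero conditional marginals are at least $b$, we also deduce a dimension-free log-Sobolev inequality with constant $(\frac54\log\frac1b+9)/\varepsilon$. As $b\to0$ our constant is $(1+o(1))\log(1/b)/\varepsilon$, which is optimal for every fixed $\varepsilon$. In particular the down-up walk mixes in $O(n\log n)$ steps for fixed $\varepsilon$ and $b$, with no assumption on degrees or on the form of the interactions. The previous bound was $O(n^2)$.

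## 1. Introduction

### 1.1 Setting

A weighted $n$-partite complex is a probability measure $\mu$ on a finite product $\prod_{i\in V}\Omega_i$, where $|V|=n$. Its facets are the points of the support, and all functions are defined on the support. Let $X\sim\mu$.

A *pinning* is the law of $X$ conditioned on an event $X_R=x_R$ of positive probability, where $R\subseteq V$ may be empty. We view it as a measure on the same product space. Pinnings correspond to links. We call $\mu$

- *connected* if the support of every pinning is connected under changes of one coordinate. Totally connected complexes have this property [Opp, Prop. 3.6].
- *$b$-marginally bounded*, for $0<b\le\frac12$, if under every pinning each event $X_i=x_i$ has probability $0$ or at least $b$.

The *maximal correlation* $\rho(Y,Z)$ is the least $\rho\ge0$ such that $|\operatorname{Cov}(u(Y),v(Z))|\le\rho\sqrt{\operatorname{Var}u(Y)\operatorname{Var}v(Z)}$ for all $u,v$. It equals $\max(\lambda_2,0)$ for the random walk on the weighted bipartite graph of $(Y,Z)$. Put $\mathcal I_{ii}=0$ and
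$$\mathcal I_{ij}=\max_x\ \rho\big(X_i,X_j\mid X_{V\setminus\{i,j\}}=x\big).$$
These are the numbers $\epsilon_{\{i,j\}}$ of [AO]. Our hypothesis, for some $0<\varepsilon<1$, is
$$\mu\text{ is connected and }\lambda_{\max}(\mathcal I)\le1-\varepsilon. \tag{H}$$
Both (H) and marginal boundedness pass to links, so all results below hold in every link.

Norms are those of $L^2(\mu)$ unless marked, and $\operatorname{Ent}g=\mathbb E[g\log g]-\mathbb Eg\log\mathbb Eg$. We write $S-i$ and $S+i$ for deletion and insertion of an element, and $\mathbf E$ for expectation over random subsets of $V$. Put
$$f_S=\mathbb E[f\mid X_S],\qquad \mathcal E(f)=\sum_{i\in V}\|f-f_{V-i}\|^2 .$$
The down-up walk (Glauber dynamics) is $Pf=\frac1n\sum_if_{V-i}$, so $\mathcal E(f)=n\langle f,(I-P)f\rangle$.

### 1.2 Previous results

Oppenheim's theorem [Opp] applies when every entry of $\mathcal I$ is at most $(1-\varepsilon)/(n-1)$. It has been improved as follows.

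1. Abdolazimi and Oveis Gharan [AO] assume an entrywise bound and a harmonically weighted row-sum bound. These force all row sums of $\mathcal I$ to be at most $1-\varepsilon$, and so imply (H). They conclude that links of codimension $k$ have $\lambda_2\le\frac{c(1-\varepsilon)}{\varepsilon(k-1)}$, for an explicit $c>1$.
2. Leake and Oveis Gharan [LO] obtain this with $c=1$ from (H) alone.
3. Chen and Liu [CL] show that (H) gives $P$ a spectral gap of at least $\varepsilon/n$. From that gap they deduce $\lambda_2\le\frac{1-\varepsilon}{1+\varepsilon(k-2)}$ for links. The gap was found independently by Guo and Zhang (see [CL]); see also [BLO].
4. Leake and Li [LL] extend the gap to block dynamics of marginals, and observe that Gaussian systems attain their bounds.

These are all bounds on second eigenvalues. The mixing time they give is $O(\varepsilon^{-1}n^2\log\frac1b)$.

The entropy inequalities I know of need further structure.

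- Chen, Liu and Vigoda [CLV] require a Markov random field of bounded degree.
- The localization method [CE], as used for example in [W], exploits the form of the Hamiltonian and needs bounds under large external fields.
- Miao and Yin [MY] get logarithmic dependence on $1/b$, assuming spectral stability along the field dynamics.
- For general measures, Marton's method [M, GSS, SS] gives a log-Sobolev constant $O\big(\frac{\log(1/b)}{b\,\varepsilon^2}\big)$ when the total-variation Dobrushin matrix $D$ has $\|D\|_{2\to2}\le1-\varepsilon$. For connected measures this is stronger than (H), since $\lambda_{\max}(\mathcal I)$ is at most the spectral radius of $D$ and can be much smaller [LO].

### 1.3 New results

Let $\operatorname{Stab}_\theta(f)=\mathbf E\|f_S\|^2$, where $S$ contains each element of $V$ independently with probability $\theta$.

**Theorem A (noise stability and higher eigenvalues).** *Assume (H). If $\|f\|=1$ and $0<\theta<1$, then*
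$$\operatorname{Stab}_\theta(f)\ \ge\ \theta^{\,\mathcal E(f)/\varepsilon}.$$
*Consequently, if $1\le r\le n$ and $f_S=0$ whenever $|S|<r$, then $\mathcal E(f)\ge r\varepsilon\|f\|^2$. Hence the number of eigenvalues of $P$ above $1-r\varepsilon/n$ is at most the number of faces with $r-1$ vertices.*

The case $r=1$ is the gap $\varepsilon/n$. Applied in each link, it implies the bounds in items 1–3 (see [CL]), and in particular the main theorem of [AO]. That gap cannot itself be increased: the bound $r\varepsilon$ is attained whenever $n\ge2r$.

For the main theorem, define
$$\Lambda(b)=\inf_{a>1}\ e^{1/(a-1)}\left[\frac a{a-1}\log\Big(1+\frac4b\Big)+\frac{2a^2\log a}{(a-1)^2}\right].$$
Taking $a=10$ gives $\Lambda(b)\le\frac54\log\frac1b+9$. Taking $a=2+\log\frac1b$ gives $\Lambda(b)\le\log\frac1b+2\log\log\frac1b+O(1)$ as $b\to0$.

**Theorem B (log-Sobolev trickle-down).** *Assume (H), and let $\mu$ be $b$-marginally bounded. Then for every $f$,*
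$$\operatorname{Ent}(f^2)\le\frac{\Lambda(b)}{\varepsilon}\,\mathcal E(f).$$
*From any starting facet, the down-up walk is within total variation distance $\delta$ of $\mu$ after $t$ steps whenever*
$$t\ \ge\ \frac{n\Lambda(b)}{\varepsilon}\,\log\frac{n\log(1/b)}{2\delta^2}.$$

Section 7 shows that for every fixed $\varepsilon$ the constant is asymptotically optimal as $b\to0$. In particular a marginal bound is necessary. Even under Dobrushin's condition, Theorem B improves the constant quoted above by a factor of order $1/(b\varepsilon)$.

The proof also gives the following. Part (ii) is the entropic form of the conclusion of [AO].

**Theorem C.** *Assume (H).*

*(i) Let $F=\sum_i\varphi_i(X_i)$ with $0\le\varphi_i\le1$, and let $\sigma^2=\sum_i\operatorname{Var}\varphi_i$. For $s>0$,*
$$\mu(F-\mathbb EF\ge s)\le\exp\Big(-\frac{\varepsilon s^2}{6\sigma^2+4s}\Big).$$

*(ii) If $\mu$ is $b$-marginally bounded, then every distribution $\nu$ on facets, with one-site marginals $\nu_i$, satisfies*
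$$\sum_i \mathrm{KL}(\nu_i\|\mu_i)\le\frac{7(1+\log(1/b))}{\varepsilon}\,\mathrm{KL}(\nu\|\mu).$$

### 1.4 Method

We delete coordinates at random, at rates given by escape probabilities of an auxiliary killed walk on $V$. If $S_t$ is the surviving set, then $t\mapsto\mathbf E\|f_{S_t}\|^2$ is log-convex (Section 3). This bounds it from below in terms of $\mathcal E(f)$. After time about $\log(1/b)$ the process is hypercontractive (Section 5), which bounds the same quantity from above. Comparing the two bounds proves Theorem B.

These two properties of the deletion process are the main new steps. The killed walk comes from [LO]. Expanding a square into pair terms is the Bochner method, as in [CL]. Passing from variance to entropy through exponential tilts follows [CE]. Differentiating in the exponent of a norm is due to Gross [G].

## 2. Dominated measures

A *kernel* on $V$ is a nonnegative matrix $p$ with zero diagonal such that $\kappa_i:=1-\sum_jp_{ij}>0$ for all $i$. We call $\mu$ *$p$-dominated* if it is connected and $\mathcal I_{ij}\le\sqrt{p_{ij}p_{ji}}$ for all $i\neq j$. Put
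$$\mathcal E_p(f)=\sum_i\kappa_i^{-1}\|f-f_{V-i}\|^2 .$$

Under (H), the Perron vectors of the irreducible blocks of $\mathcal I$ give a positive vector $h$ with $\mathcal Ih\le(1-\varepsilon)h$. Then $\mu$ is dominated by $p_{ij}=\mathcal I_{ij}h_j/h_i$, and
$$\kappa_i\ge\varepsilon,\qquad \mathcal E_p\le\mathcal E/\varepsilon. \tag{1}$$
We prove the inequalities of Theorems A and B for all $p$-dominated measures, with $\mathcal E_p$ in place of $\mathcal E/\varepsilon$.

A pinning of a $p$-dominated measure is $p$-dominated. Indeed, entries of $\mathcal I$ at pinned sites become $0$, and the other entries cannot increase. We now treat marginals and tilts.

Suppose that $\rho(X_i,X_j\mid X_R=x)\le\rho$ for all $x$. If $y$ is a function of $X_{R+i}$ and $z$ is a function of $X_{R+j}$, then conditioning on $X_R$ and applying Cauchy–Schwarz gives
$$|\langle y-y_R,\,z-z_R\rangle|\le\rho\,\|y-y_R\|\,\|z-z_R\|. \tag{2}$$

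The next lemma is a form of Kassabov's angle lemma [K]. Results like Lemma 2 also appear in [LO, LL]. We include proofs.

**Lemma 1.** *Suppose $r:=\rho(X_1,X_2)<1$. Suppose also that each pair $X_i,X_j$ among $X_1,X_2,X_3$ has maximal correlation at most $\rho_{ij}<1$ given any value of the third. Then*
$$r\le\frac{\rho_{12}+\rho_{13}\rho_{23}}{\sqrt{(1-\rho_{13}^2)(1-\rho_{23}^2)}}.$$

*Proof.* Assume $r>0$. The singular value decomposition gives mean-zero unit vectors $f(X_1)$ and $g(X_2)$ with $\mathbb E[f\mid X_2]=rg$ and $\mathbb E[g\mid X_1]=rf$. The unit vectors
$$u=\frac{f-rg}{\sqrt{1-r^2}},\qquad v=\frac{g-rf}{\sqrt{1-r^2}}$$
satisfy $u\perp g$, $v\perp f$ and $\langle u,v\rangle=-r$.

Let $H$ be the space of functions of $X_3$. By (2) with $R=\{2\}$, we have $|\langle u,z\rangle|\le\rho_{13}\|z\|$ for all $z\in\mathbb Rg+H$. Let $u'$ be the normalized component of $u$ orthogonal to $\mathbb Rg+H$. Then $\alpha:=\langle u,u'\rangle\ge\sqrt{1-\rho_{13}^2}$. Define $v'\perp\mathbb Rf+H$ symmetrically, with $\beta:=\langle v,v'\rangle\ge\sqrt{1-\rho_{23}^2}$.

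The projections of $u'$ and $v'$ onto $\operatorname{span}(f,g)$ are $\alpha u$ and $\beta v$. Therefore $\langle u',v'\rangle=-\alpha\beta r+\langle u'-\alpha u,\,v'-\beta v\rangle$, and so
$$\alpha\beta r\le|\langle u',v'\rangle|+\rho_{13}\rho_{23}.$$

Let $\bar f,\bar g$ be the components of $f,g$ orthogonal to $H$. Both $u'$ and $v'$ lie in $\operatorname{span}(\bar f,\bar g)$. We have $\langle u',\bar g\rangle=0\ne\langle u',\bar f\rangle$ and $\langle v',\bar f\rangle=0\neq\langle v',\bar g\rangle$. So this span is a plane, in which $u'$ and $v'$ are unit normals to $\bar g$ and $\bar f$. Hence
$$|\langle u',v'\rangle|=\frac{|\langle\bar f,\bar g\rangle|}{\|\bar f\|\,\|\bar g\|}\le\rho_{12}$$
by (2) with $R=\{3\}$. ∎

Consider the walk on $V$ that moves from $i$ to $j$ with probability $p_{ij}$ and dies with probability $\kappa_i$. Start it at $i\in S$. Let $p^S_{ij}$ be the probability that it reaches $S-i$ and first does so at $j$. Let $\kappa_i^S=1-\sum_{j\in S-i}p^S_{ij}$ be the probability that it never reaches $S-i$. Then $p^V=p$, and
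$$\kappa_i\le\kappa_i^{S}\le\kappa_i^{S'}\le1\qquad(i\in S'\subseteq S). \tag{3}$$
In particular $p^S$ is a kernel on $S$. The strong Markov property gives $p^{S-\ell}_{ij}=p^S_{ij}+p^S_{i\ell}\big(p^S_{\ell j}+p^S_{\ell i}\,p^{S-\ell}_{ij}\big)$, and a similar identity for $\kappa$. Thus, for distinct indices in $S$,
$$p^{S-\ell}_{ij}=\frac{p^S_{ij}+p^S_{i\ell}p^S_{\ell j}}{1-p^S_{i\ell}p^S_{\ell i}},\qquad \kappa_i^{S-\ell}=\frac{\kappa^S_i+p^S_{i\ell}\kappa^S_\ell}{1-p^S_{i\ell}p^S_{\ell i}}. \tag{4}$$

**Lemma 2.** *If $\mu$ is $p$-dominated, then the law of $X_S$ is $p^S$-dominated for every $S\subseteq V$.*

*Proof.* Connectedness is preserved by coordinate projections. For the correlation bounds we pass from $S$ to $S-\ell$, starting at $S=V$.

Fix distinct $i,j\in S-\ell$ and pin $S\setminus\{i,j,\ell\}$. Under this pinning $\rho(X_i,X_j)<1$, because on a connected support an identity $u(X_i)=v(X_j)$ forces $u$ and $v$ to be constant. Apply Lemma 1 to $X_i,X_j,X_\ell$ with the bounds $\sqrt{p^S_{ij}p^S_{ji}}$, and so on. By Cauchy–Schwarz, the numerator in that lemma is at most
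$$\sqrt{(p^S_{ij}+p^S_{i\ell}p^S_{\ell j})(p^S_{ji}+p^S_{j\ell}p^S_{\ell i})}.$$
By (4), the resulting bound is $\big(p^{S-\ell}_{ij}p^{S-\ell}_{ji}\big)^{1/2}$. ∎

Write $\operatorname{osc}\varphi=\max\varphi-\min\varphi$.

**Lemma 3.** *Let $\mu$ be $p$-dominated, and let $\mu'\propto\mu\exp\big(\sum_i\varphi_i(x_i)\big)$ with $\operatorname{osc}\varphi_i\le\kappa_i/2$. Then $\mu'$ is dominated by a kernel $p'$ with $\kappa_i'\ge\kappa_i/2$.*

*Proof.* Put $p'_{ij}=e^{\kappa_i/2}p_{ij}$. Since $1-\kappa\le(1-\kappa/2)^2\le(1-\kappa/2)e^{-\kappa/2}$, we have $\kappa_i'\ge\kappa_i/2$. The support is unchanged, so $\mu'$ is connected.

Pin all sites except $i$ and $j$, and let $\pi,\pi'$ be the resulting laws of $(X_i,X_j)$ under $\mu,\mu'$. Then $\pi'=\pi\,\alpha(x_i)\beta(x_j)/Z$, where $1\le\alpha\le A:=e^{\kappa_i/2}$ and $1\le\beta\le B:=e^{\kappa_j/2}$.

Let $u(X_i)$ and $v(X_j)$ have mean $0$ and variance $1$ under $\pi'$, and put $r=\mathbb E_{\pi'}[uv]\le1$. Choose $c$ with $\mathbb E_\pi[\alpha\cdot(u+c)]=0$. Using $\alpha^2\le A\alpha\beta$ and $\beta^2\le B\alpha\beta$, we get
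$$r+c^2=\frac{\mathbb E_\pi[\alpha\beta\,(u+c)(v+c)]}Z\le\frac{\mathcal I_{ij}}Z\,\|\alpha\cdot(u+c)\|_\pi\,\|\beta\cdot(v+c)\|_\pi\le\mathcal I_{ij}\sqrt{AB}\,(1+c^2).$$
Since $r(1+c^2)\le r+c^2$, it follows that $r\le\mathcal I_{ij}\sqrt{AB}\le\sqrt{p'_{ij}p'_{ji}}$. ∎

## 3. The deletion process

Let $\mu$ be $p$-dominated, and put $w_i^S=1/\kappa_i^S$. The *deletion process* $(S_t)$ is the continuous-time Markov chain that starts at $V$ and jumps from $S$ to $S-i$ at rate $w_i^S$. By (3), every rate is at least $1$, and the rate of a surviving site can only decrease with time.

We construct it from independent unit-intensity Poisson processes $\Pi_i$ on $(0,\infty)\times[0,\infty)$. At a point $(t,u)\in\Pi_i$, site $i$ is deleted if $i\in S_{t-}$ and $u\le w_i^{S_{t-}}$. Only points with $u\le1/\kappa_i$ matter, so this is well defined.

**Proposition 4.** *If $\|f\|=1$, then $\Phi(t)=\mathbf E\|f_{S_t}\|^2$ is log-convex, and $\Phi(t)\ge e^{-t\mathcal E_p(f)}$.*

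*Proof.* For $S\subseteq V$ put
$$A(S)=\sum_{i\in S}w_i^S(f_S-f_{S-i}),\qquad Q(S)=\langle f_S,A(S)\rangle=\sum_{i\in S}w_i^S\|f_S-f_{S-i}\|^2 .$$
Let $\mathcal G$ be the generator of the process. Since $\|f_S\|^2-\|f_{S-i}\|^2=\|f_S-f_{S-i}\|^2$, we have $\Phi'=-\mathbf E\,Q(S_t)$ and $\Phi''=-\mathbf E\,\mathcal GQ(S_t)$. We claim that
$$-\mathcal GQ(S)\ge\|A(S)\|^2 . \tag{5}$$

Fix $S$, omit the superscript $S$, and write $d_i=f_S-f_{S-i}$. Then
$$-\mathcal GQ(S)=\sum_jw_j^2\|d_j\|^2+\sum_j\sum_{i\ne j}w_j\Big(w_i\|d_i\|^2-w_i^{S-j}\|f_{S-j}-f_{S-i-j}\|^2\Big).$$
Subtract $\|A(S)\|^2=\sum_{i,j}w_iw_j\langle d_i,d_j\rangle$. The diagonal terms cancel. For an unordered pair $\{i,j\}$, put
$$y=f_{S-j}-f_{S-i-j},\qquad z=f_{S-i}-f_{S-i-j},$$
so that $d_i-d_j=y-z$. The pair contributes $w_iw_j$ times
$$\|y-z\|^2-\frac{w_i^{S-j}}{w_i}\|y\|^2-\frac{w_j^{S-i}}{w_j}\|z\|^2=\gamma_{ij}\|y\|^2+\gamma_{ji}\|z\|^2-2\langle y,z\rangle, \tag{6}$$
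where, by (4),
$$\gamma_{ij}=1-\frac{\kappa^S_i}{\kappa_i^{S-j}}=p^S_{ij}\,\frac{\kappa^S_j+p^S_{ji}\kappa^S_i}{\kappa^S_i+p^S_{ij}\kappa^S_j}\ \ge0 .$$
The fractions in $\gamma_{ij}$ and $\gamma_{ji}$ are reciprocal, so $\gamma_{ij}\gamma_{ji}=p^S_{ij}p^S_{ji}$. Lemma 2 and (2) give $\langle y,z\rangle\le(p^S_{ij}p^S_{ji})^{1/2}\|y\|\|z\|$. So (6) is nonnegative by the AM–GM inequality. This proves (5).

By Cauchy–Schwarz and (5),
$$\Phi'(t)^2=\big(\mathbf E\langle f_{S_t},A(S_t)\rangle\big)^2\le\Phi(t)\,\mathbf E\|A(S_t)\|^2\le\Phi(t)\,\Phi''(t).$$
Also $\Phi(t)>0$, since $S_t=V$ with positive probability. So $\log\Phi$ is convex. Its value at $0$ is $0$ and its slope there is $-\mathcal E_p(f)$, which gives the bound. ∎

**Proof of Theorem A.** All rates are at least $1$. So $S_t$ is contained in the set of sites $i$ for which $\Pi_i$ has no point in $(0,t]\times[0,1]$. That set contains each site independently with probability $\theta=e^{-t}$. Since $\|f_S\|$ increases with $S$, Proposition 4 gives
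$$\operatorname{Stab}_\theta(f)\ge\theta^{\mathcal E_p(f)}\qquad(\|f\|=1).$$
If $f_S=0$ whenever $|S|<r$, then $\operatorname{Stab}_\theta(f)\le\binom nr\theta^r$. Letting $\theta\to0$ gives $\mathcal E_p(f)\ge r$. Now apply (1).

The condition on $f$ says that it is orthogonal to the indicators of all faces with $r-1$ vertices. The eigenvalue count therefore follows from the min-max principle. ∎

The case $r=1$ says that $\operatorname{Var}f\le\mathcal E_p(f)$. For $f=\sum_i\varphi_i(X_i)$ we have $\|f-f_{V-i}\|^2\le\operatorname{Var}\varphi_i$. So every $p$-dominated measure satisfies
$$\operatorname{Var}\Big(\sum_i\varphi_i(X_i)\Big)\le\sum_i\frac{\operatorname{Var}\varphi_i}{\kappa_i}. \tag{7}$$

## 4. One-site marginals

**Lemma 5.** *Let $\mu$ be $p$-dominated, and let $F=\sum_i\varphi_i(X_i)$ with $\mathbb E\varphi_i=0$ and $\operatorname{osc}\varphi_i\le\kappa_i/2$. Then*
$$\log\mathbb Ee^F\le\frac32\sum_i\frac{\operatorname{Var}\varphi_i}{\kappa_i}.$$

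*Proof.* For $0\le t\le1$, let a subscript $t$ refer to the measure proportional to $e^{tF}\mu$. Put $G=\sum_i\varphi_i^2/\kappa_i$ and $v(t)=\mathbb E_tG$. Note that $|\varphi_i|\le\kappa_i/2$. By Lemma 3 and (7),
$$\operatorname{Var}_tF\le2v(t),\qquad\operatorname{Var}_tG\le2\sum_i\frac{\mathbb E_t\varphi_i^4}{\kappa_i^3}\le\frac{v(t)}2 .$$
So $v'(t)=\operatorname{Cov}_t(F,G)\le v(t)$, and hence $v(t)\le e^tv(0)$. Taylor's formula gives
$$\log\mathbb Ee^F=\int_0^1(1-t)\operatorname{Var}_tF\,dt\le2(e-2)\,v(0)\le\tfrac32v(0).\qquad∎$$

We will use the Gibbs variational inequality: if $g\ge0$ and $\mathbb Eg=1$, then
$$\operatorname{Ent}g\ge\mathbb E[gF]-\log\mathbb Ee^F\quad\text{for all }F. \tag{8}$$
For such a $g$, write $g_i=\mathbb E[g\mid X_i]$. If $\mu$ is $b$-marginally bounded, then $0\le g_i\le1/b$.

**Lemma 6.** *Let $\mu$ be $p$-dominated and $b$-marginally bounded, and put $K=4/b$. If $g\ge0$ and $\mathbb Eg=1$, then for every $S\subseteq V$,*
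$$\sum_{i\in S}\kappa_i^S\operatorname{Var}g_i\le K\operatorname{Ent}g .$$

*Proof.* For $i\in S$ let $\varphi_i=\frac b2\kappa_i^S(g_i-1)$. It has mean zero and oscillation at most $\kappa_i^S/2$. By Lemma 2, we may apply Lemma 5 to the law of $X_S$. With (8) this gives
$$\operatorname{Ent}g\ge\Big(\frac b2-\frac{3b^2}8\Big)\sum_{i\in S}\kappa_i^S\operatorname{Var}g_i .$$
The coefficient is at least $b/4$, because $b\le\frac12$. ∎

**Proof of Theorem C.** (i) By Lemma 5 and (1), $\log\mathbb Ee^{\lambda(F-\mathbb EF)}\le3\lambda^2\sigma^2/(2\varepsilon)$ for $0\le\lambda\le\varepsilon/2$. Apply Markov's inequality with $\lambda=\varepsilon s/(3\sigma^2+2s)$.

(ii) Put
$$g=\frac\nu\mu,\qquad\psi_i=\frac{g_i-1}{g_i+1},\qquad\Delta_i=\mathbb E\frac{(g_i-1)^2}{g_i+1}.$$
Then $|\psi_i|\le1$, $\operatorname{Cov}(g,\psi_i)=\Delta_i$ and $\operatorname{Var}\psi_i\le\Delta_i$. Lemma 5 and (8), applied with $\varphi_i=\frac{\kappa_i}4(\psi_i-\mathbb E\psi_i)$, give
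$$\mathrm{KL}(\nu\|\mu)=\operatorname{Ent}g\ge\Big(\frac14-\frac3{32}\Big)\sum_i\kappa_i\Delta_i\ge\frac\varepsilon7\sum_i\Delta_i .$$
It remains to show that $\mathrm{KL}(\nu_i\|\mu_i)=\operatorname{Ent}g_i\le(1+\log\frac1b)\Delta_i$. This follows from
$$x\log x-x+1\le\big(1+\max(\log x,0)\big)\frac{(x-1)^2}{x+1}\qquad(x\ge0).$$
For $x\le1$, use $\log x\le2(x-1)/(x+1)$. For $x\ge1$, the inequality is equivalent to $(3x-1)\log x\le2x(x-1)$. That holds because $\log x\le(x-1)/\sqrt x$ and $3x-1\le2x^{3/2}$. ∎

## 5. Hypercontractivity of the deletion process

In this section $\mu$ is $p$-dominated and $b$-marginally bounded, $K=4/b$, and $f\ge0$. For $R\subseteq V$ and $1\le q\le2$, put
$$M(R,q)=\mathbb E\Big[\big(\mathbb E[f^{2/q}\mid X_R]\big)^q\Big].$$
Then $M(R,2)=\|f_R\|^2$ and $M(\emptyset,q)=\|f\|_{2/q}^2$. By Jensen's inequality, $M$ is nondecreasing in $R$.

**Lemma 7.** *Fix $R,S\subseteq V$ and $s\ge0$. Let $B\subseteq S$ contain each $i\in S$ independently, with probability at most $1-e^{-s\kappa_i^S}$. If $q>1$ and $q':=1+(q-1)e^{Ks}\le2$, then*
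$$\mathbf E\,M(R\cup B,q')\le M(R,q).$$

*Proof.* By continuity we may assume $f>0$. Start from $R(0)=R$ and add each $i\in S$ independently at rate $\kappa_i^S$. Put $q(t)=1+(q-1)e^{Kt}$. Since $R(s)$ stochastically dominates $R\cup B$, it suffices to show that $\mathbf E\,M(R(t),q(t))$ is nonincreasing on $[0,s]$. For this it is enough that, for all $U\subseteq V$ and $1<q\le2$,
$$\sum_{i\in S}\kappa_i^S\big(M(U+i,q)-M(U,q)\big)+K(q-1)\,\partial_qM(U,q)\le0. \tag{9}$$

Condition on $X_U$. Under this pinning, put $m=\mathbb Ef^{2/q}$ and $g=f^{2/q}/m$. Differentiation gives $\partial_q(m^q)=-m^q\operatorname{Ent}g$. So the left side of (9) is the average over these pinnings of
$$m^q\Big[\sum_{i\in S}\kappa_i^S\big(\mathbb Eg_i^q-1\big)-K(q-1)\operatorname{Ent}g\Big].$$
By concavity, $x^{q-1}\le1+(q-1)(x-1)$, and so $\mathbb Eg_i^q-1\le(q-1)\operatorname{Var}g_i$. The pinning is $p$-dominated and $b$-marginally bounded. Lemma 6 therefore shows that the bracket is at most $0$. ∎

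The set $S_t$ does not have independent coordinates. We cover it by a union of sets, each of which has independent coordinates given the past.

**Proposition 8.** *Let $a>1$, and put*
$$T=\frac a{a-1}\log(1+K)+\frac{2a^2\log a}{(a-1)^2},\qquad q=1+e^{-1/(a-1)}.$$
*Then $\mathbf E\|f_{S_T}\|^2\le\|f\|_{2/q}^2$.*

*Proof.* Choose an integer $L\ge1$ with $a^L\ge\max_i1/\kappa_i$. For $1\le m\le L$, put
$$s_m=\frac1{Ka^m},\qquad\tau_m=a^{1-m}\log(1+Ka^{2m}).$$
Define times $0=t_L<t_{L-1}<\dots<t_0$ by $t_{m-1}=t_m+\tau_m$. Then
$$t_0\le\sum_{m\ge1}a^{1-m}\big(\log(1+K)+2m\log a\big)=T .$$
Write $S(m)=S_{t_m}$, and define
$$B_m=\Big\{i\in S(m):\ w_i^{S(m)}\le a^m\ \text{ and }\ \Pi_i\cap\big((t_m,t_{m-1}]\times[0,a^{m-1}]\big)=\emptyset\Big\}.$$

*Step 1: $S_T\subseteq B_1\cup\dots\cup B_L$.* Let $i\in S_T\subseteq S(0)$. Let $m\ge1$ be least with $w_i^{S(m)}\le a^m$. It exists because $m=L$ qualifies. Then $w_i^{S(m-1)}\ge a^{m-1}$. This follows from minimality if $m>1$, and from the fact that rates are at least $1$ if $m=1$.

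Rates decrease with time, so the rate of $i$ is at least $a^{m-1}$ throughout $(t_m,t_{m-1}]$. A point of $\Pi_i$ in the rectangle defining $B_m$ would therefore have deleted $i$. Hence $i\in B_m$.

*Step 2: the conditional law of $B_m$.* Let $\mathcal F_m$ be generated by the Poisson processes up to time $t_m$. Given $\mathcal F_m$, the events $\{i\in B_m\}$ for $i\in S(m)$ are independent. Such an event has probability $0$ unless $\kappa_i^{S(m)}\ge a^{-m}$. In that case, with $y=s_ma^{-m}$, its probability is
$$e^{-a^{m-1}\tau_m}=\frac y{1+y}\le1-e^{-y}\le1-e^{-s_m\kappa_i^{S(m)}}.$$

*Step 3: iteration.* For $0\le m\le L$, put
$$R_m=\bigcup_{j>m}B_j,\qquad q_m=1+\exp\Big(-K\sum_{j=1}^ms_j\Big).$$
The set $R_m$ is $\mathcal F_m$-measurable, $R_{m-1}=R_m\cup B_m$, and $q_{m-1}=1+(q_m-1)e^{Ks_m}\le2$. By Step 2 and Lemma 7,
$$\mathbf E\big[M(R_{m-1},q_{m-1})\mid\mathcal F_m\big]\le M(R_m,q_m).$$
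We have $q_0=2$ and $R_L=\emptyset$. Also $q_L\ge q$, since $K\sum_js_j\le1/(a-1)$. With Step 1,
$$\mathbf E\|f_{S_T}\|^2\le\mathbf E\,M(R_0,2)\le M(\emptyset,q_L)=\|f\|^2_{2/q_L}\le\|f\|_{2/q}^2.\qquad∎$$

## 6. Proof of Theorem B

Let $\mu$ be $p$-dominated and $b$-marginally bounded. Fix $a>1$, take $T$ and $q$ from Proposition 8, and put $C=T/(q-1)$. This number depends only on $a$ and $b$, and its infimum over $a$ is $\Lambda(b)$.

**Functions of small support.** Let $f\ge0$ with $\|f\|=1$. Propositions 4 and 8 and Hölder's inequality give
$$e^{-T\mathcal E_p(f)}\le\mathbf E\|f_{S_T}\|^2\le\|f\|_{2/q}^2\le\mu(f\ne0)^{q-1}.$$
By homogeneity, every nonzero $f\ge0$ satisfies
$$\|f\|^2\log\frac1{\mu(f\ne0)}\le C\,\mathcal E_p(f). \tag{10}$$

**Tensor powers.** Inequalities like (10) are known to imply log-Sobolev inequalities up to a constant factor. The tensor power trick avoids that loss.

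Pinnings of $\mu^{\otimes N}$ are products of pinnings of $\mu$. So $\mu^{\otimes N}$ is $b$-marginally bounded, and it is dominated by the block-diagonal kernel made of $N$ copies of $p$. Let $\mathcal E^{(N)}$ be the corresponding form. Then (10) holds for $\mu^{\otimes N}$ and $\mathcal E^{(N)}$ with the same $C$.

Let $f\ge0$ with $\|f\|=1$, put $h=\operatorname{Ent}(f^2)$, and fix $\eta>0$. Put
$$F=f^{\otimes N},\qquad A=\{F^2\ge e^{N(h-\eta)}\}.$$
Markov's inequality gives $\mu^{\otimes N}(A)\le e^{-N(h-\eta)}$. The law of large numbers under $(f^2\mu)^{\otimes N}$ gives $\|F1_{A^c}\|\to0$.

We have $\mathcal E^{(N)}(F)=N\mathcal E_p(f)$, and $\mathcal E^{(N)}(G)\le N\big(\sum_i\kappa_i^{-1}\big)\|G\|^2$ for every $G$. Since $\sqrt{\mathcal E^{(N)}}$ is a seminorm, $\mathcal E^{(N)}(F1_A)/N\to\mathcal E_p(f)$. Apply (10) to $F1_A$, divide by $N$, and let $N\to\infty$. This gives $h-\eta\le C\mathcal E_p(f)$.

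Let $\eta\to0$ and optimize over $a$. Since $\mathcal E_p(|f|)\le\mathcal E_p(f)$, we obtain
$$\operatorname{Ent}(f^2)\le\Lambda(b)\,\mathcal E_p(f)\quad\text{for all }f.$$
By (1), this proves the inequality in Theorem B.

**Mixing.** For $g\ge0$ with $\mathbb Eg=1$, Jensen's inequality gives $\operatorname{Ent}g\ge-2\log\mathbb E\sqrt g\ge\operatorname{Var}\sqrt g$. By homogeneity, $\operatorname{Var}\sqrt g\le\operatorname{Ent}g$ for all $g\ge0$. Applying this conditionally on each $X_{V-i}$ gives
$$\frac\varepsilon{\Lambda(b)}\operatorname{Ent}g\le\mathcal E(\sqrt g)\le\sum_i\big(\operatorname{Ent}g-\operatorname{Ent}g_{V-i}\big).$$
By convexity of entropy,
$$\operatorname{Ent}(Pg)\le\frac1n\sum_i\operatorname{Ent}g_{V-i}\le\Big(1-\frac\varepsilon{n\Lambda(b)}\Big)\operatorname{Ent}g .$$
Every facet has mass at least $b^n$, so the initial relative entropy is at most $n\log(1/b)$. Pinsker's inequality gives the stated mixing time. ∎

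## 7. Sharpness

Fix $0<\varepsilon<1$ and $m\ge2$. Let $X_1$ be uniform on $\{1,\dots,m\}$. With probability $1-\varepsilon$ let $X_2=X_1$, and otherwise let $X_2$ be an independent uniform value. This measure has full support, has $\mathcal I_{12}=1-\varepsilon$, and is $(\varepsilon/m)$-marginally bounded. For $f=\psi(X_1)+\psi(X_2)$,
$$\operatorname{Var}f=2(2-\varepsilon)\operatorname{Var}\psi,\qquad\mathcal E(f)=2\big(1-(1-\varepsilon)^2\big)\operatorname{Var}\psi=\varepsilon\operatorname{Var}f .$$
Appending independent fair bits extends the next two examples to any larger number of parts.

**Theorem A is sharp.** Choose $\psi$ of mean zero with $\|f\|=1$. On $r$ independent copies of the system, let $F=f^{\otimes r}$. Then (H) holds, $F_S=0$ whenever $|S|<r$, and $\mathcal E(F)=r\varepsilon$. So the bound $r\varepsilon$ is attained. It follows that the factor $1/\varepsilon$ in the exponent of Theorem A cannot be lowered.

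**Theorem B is asymptotically sharp as $b\to0$.** Take $m=\lfloor\varepsilon/b\rfloor$, and let $\psi$ be the indicator of one point. Then $\mu(f\ne0)\le2/m$, so Jensen's inequality gives $\operatorname{Ent}(f^2)\ge\|f\|^2\log(m/2)$. On the other hand, $\mathcal E(f)\le\varepsilon\|f\|^2$. So any valid constant is at least $\varepsilon^{-1}\log(m/2)$. Together with Theorem B, this shows that for each fixed $\varepsilon$ the best constant is
$$(1+o(1))\,\frac{\log(1/b)}{\varepsilon}\qquad(b\to0).$$

**The order $1/\varepsilon$ is also needed for fixed $b$.** Consider the Curie–Weiss measure
$$\mu(x)\propto\exp\Big(\frac{1-\varepsilon}n\sum_{i<j}x_ix_j\Big),\qquad x\in\{\pm1\}^n.$$
Its Dobrushin influences are at most $(1-\varepsilon)/n$, so it satisfies (H) by the comparison from [LO] quoted in Section 1.2. It is $\frac19$-marginally bounded. For $f=\sum_ix_i$ we have $\mathcal E(f)\le n$, and it is classical that $\operatorname{Var}f/n\to1/\varepsilon$. A log-Sobolev inequality with constant $C$ implies $\operatorname{Var}f\le\frac C2\mathcal E(f)$. Hence a constant valid for all $n$ must be at least $2/\varepsilon$.
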